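\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{mdframed}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\aav}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\vU}{\mathbf{U}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\vN}{\mathbf{N}}
\newcommand{\vZ}{\mathbf{Z}}
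\newcommand{\vz}{\mathbf{z}}
\newcommand{\vB}{\mathbf{B}}
\newcommand{\vH}{\mathbf{H}}
\newcommand{\tA}{\mathbb{A}}
\newcommand{\bfphi}{\boldsymbol{\varphi}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{\bf Thermally driven convection as a hydrodynamic limit of the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Boltzmann equation with gravity in a bounded container whose wall has a non--constant temperature. We prove that renormalized solutions converge, on any finite time interval, to weak solutions of the Oberbeck--Boussinesq system with a non--local boundary condition. The scaled wall temperature, force and initial fluctuation may be arbitrarily large, and the data may be ill--prepared. This extends the Bardos--Golse--Levermore program to a thermally driven gas. The main step is a relative entropy bound of the order of the squared Knudsen number, which in this setting does not follow from the H--theorem.
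\end{abstract}

{\small
\noindent{\bf 2020 Mathematics Subject Classification:} 35Q20 (primary); 35Q30, 76P05, 35B25 (secondary).

\tableofcontents
}

\section{Introduction}

A gas that is pulled by gravity and heated unevenly through the wall of its container starts to circulate. On the scale of the container, this motion is usually modelled by the Oberbeck--Boussinesq system. On the scale of the mean free path, it obeys the Boltzmann equation. Passing from the second description to the first is the instance of Hilbert's sixth problem that contains Rayleigh--B\'enard convection.

Bardos, Golse and Levermore \cite{BGL} proposed to carry out such limits for large data and all times, starting from the renormalized solutions of DiPerna and Lions \cite{DL}. Without boundaries, their program was completed by Golse and Saint-Raymond \cite{GSR1,GSR2}; see also Lions and Masmoudi \cite{LM2}, and Levermore and Masmoudi \cite{LevM}. Containers with Maxwell's reflection law were treated by Masmoudi and Saint-Raymond \cite{MSR}, Saint-Raymond \cite{SR}, and Jiang and Masmoudi \cite{JM}, on the basis of Mischler's existence theory \cite{Mi2}; for prescribed inflow see Jiang and Zhang \cite{JZ}. In \cite{JM,MSR,SR} the wall has a \emph{constant} temperature. The H--theorem then bounds the relative entropy by the square of the Knudsen number, and the whole analysis starts from this bound.

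A wall with variable temperature drives the gas away from equilibrium, and the relative entropy is no longer monotone. The hydrodynamic limits known to us in this case are perturbative. Esposito, Marra and Lebowitz \cite{EML} constructed kinetic solutions near a given smooth Boussinesq flow in a slab. Arkeryd et al.\ \cite{AEMN} obtained stable convective solutions near the first bifurcation. Esposito, Guo, Kim and Marra \cite{EGKM} derived the steady and the unsteady limit in general domains, for small forcing and small perturbations. These methods require:
\begin{itemize}
\item a smooth solution of the target problem, or smallness of the scaled data;
\item initial data adjusted to the limit flow.
\end{itemize}

We remove both requirements. Our guide is the work of Fanelli and Feireisl \cite{FF} on the low Mach number limit of the compressible Navier--Stokes--Fourier system with prescribed boundary temperature. They obtain uniform bounds from the ballistic energy of Chaudhuri and Feireisl \cite{CF}, which trades the heat flux through the wall for an interior term. They then eliminate sound waves by compensated compactness, although the wall produces large errors in the acoustic equation. We develop a kinetic version of this scheme, which gives:
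\begin{itemize}
\item the entropy bound for wall temperature profiles and gravitational potentials of any size;
\item convergence for large, ill--prepared data, on time intervals of any length, to weak solutions satisfying an energy inequality.
\end{itemize}

\subsection{Primitive Boltzmann system}

Let $\Omega\subset\R^3$ be a smooth bounded domain with outer normal $\vn$, and let $T>0$ be arbitrary. The Knudsen, Mach and Strouhal numbers are all equal to $\ep$. The distribution function $F=F(t,x,v)\ge0$ solves
\begin{mdframed}
\begin{equation}\label{BE}
\V F:=\ep\partial_tF+v\cdot\Grad F+\ep\Grad G\cdot\nabla_vF
=\frac1\ep\int_{\R^3}\int_{S^2}(F'F_*'-FF_*)\,b(v-v_*,\omega)\dd\omega\dd v_* .
\end{equation}
\end{mdframed}
Here $F_*,F',F_*'$ are the values of $F$ at $v_*$, $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. The kernel is a hard potential with Grad's cut--off,
\begin{equation}\label{kernel}
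b(z,\omega)=|z|^\ell\, b_0(|z\cdot\omega|/|z|),\qquad 0\le\ell\le1,\qquad 0<b_0(c)\le Cc\ \text{ for }0<c\le1,
\end{equation}
which includes hard spheres. The gravitational potential and the wall temperature satisfy
\begin{equation}\label{forcing}
G\in C^\infty(\overline\Omega),\quad\int_\Omega G=0,\qquad
\vartheta_B=1+\ep\fT_B,\quad \fT_B\in C^2([0,T]\times\overline\Omega).
\end{equation}
Any extension of the boundary values of $\fT_B$ may be used. At the wall we impose Maxwell's law with a fixed accommodation coefficient $\alpha\in(0,1]$: for $v\cdot\vn<0$,
\begin{equation}\label{BC0}
F(v)=(1-\alpha)F(R_xv)+\frac{\alpha\, e^{-|v|^2/(2\vartheta_B)}}{2\pi\vartheta_B^2}\int_{\R^3}F(v_*)(v_*\cdot\vn)^+\dd v_*,
\qquad R_xv=v-2(v\cdot\vn)\vn .
\end{equation}

\subsection{Static solutions}

If $\fT_B=0$, the problem has the static solution $rM$, where
\[
r=e^{\ep G(x)},\qquad M=(2\pi)^{-3/2}e^{-|v|^2/2}.
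\]
We use it as the reference state for every $\fT_B$ and write $F=rMf$. Set
\[
\av{\phi}=\int_{\R^3}\phi M\dd v,\qquad \aav{\Phi}=\iiint\Phi\, bMM_*\dd\omega\dd v_*\dd v .
\]
Condition \eqref{BC0} becomes
\begin{equation}\label{BC}
f=\mathcal Kf:=(1-\alpha)f\circ R_x+\alpha\overline f\qquad\text{for }v\cdot\vn<0,
\end{equation}
with
\[
\overline f=mw,\qquad m=\sqrt{2\pi}\av{f(v\cdot\vn)^+},\qquad w=\vartheta_B^{-2}e^{\ep\psi|v|^2/2},\qquad\psi=\fT_B/\vartheta_B .
\]
Note that $\av{(f-\overline f)(v\cdot\vn)^+}=0$. We shall use the polynomials
\[
W=1+|v|^2,\qquad\zeta=\tfrac12(|v|^2-5),\qquad\tA=v\otimes v-\tfrac13|v|^2\mathbb I,\qquad\vB=\zeta v,
\]
the sets $\Omega_\tau=(0,\tau)\times\Omega$ and $\Sigma_\tau=(0,\tau)\times\partial\Omega$, and a smooth field $\vN$ on $\overline\Omega$ equal to $-\Grad{\rm dist}(x,\partial\Omega)$ near $\partial\Omega$. Lebesgue and surface measures are omitted from integrals. Throughout, $\ep$ is small, and constants hidden in $\lesssim$ do not depend on it.

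\subsection{Target Oberbeck--Boussinesq system}

Let $\fR,\vU,\fT$ be the limit fluctuations of density, velocity and temperature, and put
\begin{equation}\label{Theta}
\Theta=\fT-\frac{2}{5|\Omega|}\int_\Omega\fT .
\end{equation}
The target problem is
\begin{mdframed}
\begin{equation}\label{OB}
\begin{aligned}
\Div\vU=0,\qquad \fR+\fT&=G+\frac1{|\Omega|}\int_\Omega\fT,\\
\partial_t\vU+\Div(\vU\otimes\vU)+\Grad\pi&=\mu\Delta_x\vU+\fR\Grad G,\\
\tfrac52\big(\partial_t\Theta+\vU\cdot\Grad\Theta\big)-\vU\cdot\Grad G&=\kappa\Delta_x\Theta,
\end{aligned}
\end{equation}
with the boundary conditions
\begin{equation}\label{OBb}
\vU|_{\partial\Omega}=0,\qquad\Theta|_{\partial\Omega}=\fT_B-\frac{2}{3|\Omega|}\int_\Omega\Theta .
\end{equation}
\end{mdframed}
The coefficients $\mu,\kappa>0$ are defined in \eqref{coef}. The second condition in \eqref{OBb} says that $\fT=\fT_B$ on $\partial\Omega$. It is the non--local condition found for compressible fluids by Bella, Feireisl and Oschmann \cite{BFO}, in the case of a monatomic perfect gas.

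A \emph{weak solution} has $\vU,\Theta\in C_{\rm weak}([0,T];L^2(\Omega))\cap L^2(0,T;W^{1,2}(\Omega))$. It satisfies the constraints and \eqref{OBb} almost everywhere. The evolution equations hold against smooth test functions compactly supported in $[0,T)\times\Omega$, which are solenoidal in the momentum equation.

\subsection{Hydrodynamic limit, main ideas of the proof}

The argument is arranged as follows.
\begin{enumerate}[(i)]
\item Section \ref{sW} defines weak solutions of the kinetic problem and proves that they exist.
\item Section \ref{sM} contains the main theorem.
\item Section \ref{sU} proves that the relative entropy is of order $\ep^2$.
\item Section \ref{sC} gives compactness in space up to the wall, and identifies the limit except for the convective terms.
\item Section \ref{sA} treats these terms and the energy inequality.
\end{enumerate}

Step (iii) is the core. The entropy balance contains the heat flux through the wall, weighted by $\psi$. The entropy production at the wall alone bounds this term by $O(\ep)$, whereas $O(\ep^2)$ is needed. The ballistic energy method would subtract the local energy balance multiplied by $\psi$. That balance is not known for general renormalized solutions, and its flux is a third moment of $F$, which the entropy does not control.

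We subtract instead the energy balance of a \emph{bounded renormalization} of $f$. This creates two errors. The first is a conservation defect in the interior. We bound it pointwise by the entropy and its production, with no a priori information on their size. The second is the difference between the true and the renormalized heat flux at the wall. It is dangerous where the mass flux $m$ is far from $1$. Comparing the true and the renormalized momentum balances, we show that the total mass flux through that part of the wall is \emph{quadratic} in the fluctuation. Gr\"onwall's lemma then closes the estimate.

Several tools are borrowed. The square root renormalization and the algebraic decompositions of fluxes and defects are due to Golse and Saint-Raymond \cite{GSR2}. The splitting into essential and residual sets comes from Feireisl and Novotn\'y \cite{FN}. The multiplier $v\cdot\vN$ is classical, see \cite{AM,MSR,Mi2}. The cancellation in step (v) is that of Lions and Masmoudi \cite{LM1,LM2}. As in \cite{FF}, it is applied with errors that are only $o(1)$ on the acoustic time scale.

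\section{Weak solutions to the primitive system}\label{sW}

Let $h(z)=z\log z-z+1$. For $y,z\ge0$,
\begin{equation}\label{Y}
(\sqrt z-1)^2\le h(z),\qquad zy\le h(z)+e^y,\qquad|z-1|y\le h(z)+y^2e^y .
\end{equation}
The last two inequalities follow from $(z-1)y\le h(z)+e^y-1-y$, valid for all $y\in\R$. We introduce
\begin{gather*}
E=\av{h(f)},\qquad H(t)=\int_\Omega rE(t,\cdot),\qquad q=\sqrt{f'f_*'}-\sqrt{ff_*},\qquad D=\aav{q^2},\\
J=\av{\overline f\,h(f/\overline f)(v\cdot\vn)^+}\quad\text{on }\Sigma_T,
\end{gather*}
with $J=0$ where $m=0$. The function $J$ is the Darroz\`es--Guiraud information, and $D$ is a lower bound for the entropy production $\frac14\aav{(f'f_*'-ff_*)\log(f'f_*'/ff_*)}$. We often use the identity
\begin{equation}\label{qid}
f'f_*'-ff_*=q^2+2q\sqrt{ff_*}.
\end{equation}

\begin{Definition}[{\bf Weak solution to the Boltzmann system}]\label{Def}
Fix $K>0$. A function $F=rMf\ge0$ is a \emph{weak solution} of \eqref{BE}, \eqref{BC0} if it has the following properties.
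\begin{itemize}
\item {\bf Regularity.} $F\in C([0,T];L^1(\Omega\times\R^3))$, the total mass is constant, $H$ is bounded, and $D\in L^1(\Omega_T)$. There is a non--negative trace on $\Sigma_T\times\R^3$, also denoted by $f$, which satisfies \eqref{BC} and $J,\av{fW|v\cdot\vn|}\in L^1(\Sigma_T)$.

\item {\bf Renormalized equation.} For $\beta\in C^1[0,\infty)$ with $\beta$ and $(1+z)\beta'(z)$ bounded, $\phi\in C^1_c([0,T]\times\overline\Omega\times\R^3)$ and $\tau\in[0,T]$,
\begin{multline}\label{Green}
\ep\Big[\int_\Omega r\av{\beta(f)\phi}\Big]_0^\tau+\int_{\Sigma_\tau}r\av{\beta(f)\phi\,v\cdot\vn}-\int_{\Omega_\tau}r\av{\beta(f)\V\phi}\\
=\frac1\ep\int_{\Omega_\tau}r^2\aav{\phi\,\beta'(f)(f'f_*'-ff_*)}.
\end{multline}

\item {\bf Entropy and wall pressure inequalities.} There are non--negative $\mathfrak e,\mathfrak p\in L^\infty(0,T)$ such that, for a.a.\ $\tau$,
\begin{gather}
H(\tau)+\mathfrak e(\tau)+\frac1{\ep^2}\int_{\Omega_\tau}r^2D+\frac\alpha\ep\int_{\Sigma_\tau}rJ
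\le H(0)-\int_{\Sigma_\tau}r\psi\av{f\zeta\,v\cdot\vn}+K\ep\,\mathfrak p(\tau),\label{Ent}\\
\mathfrak p(\tau)+\int_{\Sigma_\tau}r\av{f(v\cdot\vn)^2}+\ep\Big[\int_\Omega r\av{f\,v\cdot\vN}\Big]_0^\tau
\le\int_{\Omega_\tau}r\av{f\,\V(v\cdot\vN)}+K\int_0^\tau\mathfrak e .\label{Pre}
\end{gather}
\end{itemize}
\end{Definition}

Classical solutions satisfy \eqref{Ent}, \eqref{Pre} with $\mathfrak e=\mathfrak p=0$. The first is the H--theorem, see \eqref{flux} below, and the second is the momentum balance tested with $\vN$. The defects $\mathfrak e,\mathfrak p$ record possible losses in the approximation, in the manner of \cite{LM2}. No bound on them uniform in $\ep$ is assumed.

\subsection{Coercivity of the collision operator}

Let $\nu=(1+|v|)^\ell$, $\|s\|^2=\av{s^2}$, $\|s\|_\nu^2=\av{\nu s^2}$, and $\{s\}=s+s_*-s'-s_*'$. Let $\Pi$ be the orthogonal projection of $L^2(M\dd v)$ onto $\mathcal N={\rm span}\{1,v_1,v_2,v_3,|v|^2\}$. Grad's spectral gap estimate \cite{Gr} states that
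\begin{equation}\label{gap}
\|s-\Pi s\|_\nu^2\lesssim\aav{\{s\}^2}\qquad\text{whenever }\|s\|_\nu<\infty .
\end{equation}
The bracket $\aav{\cdot}$ is invariant under $v\leftrightarrow v_*$ and $(v,v_*)\leftrightarrow(v',v_*')$. Since $\int b\dd\omega\lesssim\nu+\nu_*$,
\begin{equation}\label{bil}
\aav{(s\,\tilde s_*)^2}^{1/2}\lesssim\|s\|_\nu\|\tilde s\|+\|s\|\|\tilde s\|_\nu .
\end{equation}
By \eqref{gap} and the Lax--Milgram lemma, each polynomial $Y\perp\mathcal N$ determines a unique $\widehat Y\perp\mathcal N$ with $\|\widehat Y\|_\nu<\infty$ and
\begin{equation}\label{hat}
\av{Ys}=\aav{\widehat Y\{s\}}=\tfrac14\aav{\{\widehat Y\}\{s\}}\qquad\text{whenever }\|s\|_\nu<\infty .
\end{equation}
Invariance under orthogonal maps gives constants $\mu,\kappa>0$ such that
\begin{equation}\label{coef}
\av{\widehat\tA_{ij}\tA_{kl}}=\mu\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\quad
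\av{\widehat\vB_i\vB_j}=\kappa\delta_{ij},\quad\av{\widehat\tA_{ij}\vB_k}=\av{\widehat\vB_k\tA_{ij}}=0 .
\end{equation}

\subsection{Existence of global in time weak solutions}

For fixed $\ep$, the construction follows Arkeryd and Maslova \cite{AM} and Mischler \cite{Mi1,Mi2}. We give it because we need \eqref{Ent} and \eqref{Pre} with $K$ independent of $\ep$.

Let $\mathcal Q_k(F)$ be the collision integral in \eqref{BE}, with the kernel restricted to $|z|\le k$, $1/k\le|z\cdot\omega|/|z|\le1-1/k$, and divided by $1+k^{-1}\int F\dd v$. We use the following stability theorem, which involves no boundary condition. Its interior part is due to DiPerna and Lions \cite{DL,DL2}; see \cite{Li,Mi1} for force fields. The assertions on traces are from \cite[Sections 4--6]{Mi2}.

\medskip
\noindent{\bf (S)} \emph{Fix $\ep$. Let $F_k=rMf_k\ge0$ solve $\V F_k=\ep^{-1}\mathcal Q_k(F_k)$, let $F_k(0)\to F_0$ in $L^1$, and let $\sup_tH_k$ and the total entropy production be bounded. Then a subsequence converges in $C_{\rm weak}([0,T];L^1)$ to some $F=rMf\in C([0,T];L^1)$, which has a trace satisfying \eqref{Green}. The entropy production on each $\Omega_\tau$ is lower semicontinuous. The truncated traces $\min\{f_k,L\}$ have weak-(*) limits, and these increase a.e.\ to the trace of $f$ as $L\to\infty$.}

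\begin{Proposition}\label{Ex}
There are $K,\ep_0>0$ such that, for $\ep\le\ep_0$, every datum $F_0\ge0$ with $H(0)<\infty$ gives rise to a weak solution on $[0,T]$.
\end{Proposition}

\begin{proof}
\emph{Approximation.} For $k\ge2$ we solve $\V F_k=\ep^{-1}\mathcal Q_k(F_k)$ with
\[
f_k(0)=\min\{k,\max\{f_0,1/k\}\},\qquad f_k=(1-1/k)\mathcal Kf_k+1/k\quad\text{for }v\cdot\vn<0 .
\]
Consider the norms $(\int|F|^pe^{(p-1)\sqrt W})^{1/p}$, with the additional weight $|v\cdot\vn|$ on the boundary. The reflection operator has norm $1$ for $p=1$ and is bounded for $p=2$. By interpolation, $(1-1/k)\mathcal K$ is a strict contraction for $p=1$ and for some $p>1$. On non--negative functions, $\mathcal Q_k$ is Lipschitz in $L^1$, its gain and loss parts grow at most linearly in these norms, and $\ep^{-1}\mathcal Q_k(F)+cF\ge0$ for some $c=c(k,\ep)$.

We iterate the linear inflow problem (see \cite{BP})
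\[
(\V+c)F^{i+1}=\ep^{-1}\mathcal Q_k(F^i)+cF^i,
\]
computing the incoming datum from the outgoing trace of $F^i$. With the weight $e^{-\lambda t}$ and $\lambda$ large, the iteration is a contraction for $p=1$ and is bounded for the chosen $p>1$, traces included. Its limit $F_k$ and the trace of $F_k$ have finite moments of all orders and finite entropy. Moreover, $f_k$ has a positive lower bound. The balances of mass, momentum and entropy are therefore justified.

\emph{Bounds.} Define two functionals of the outgoing trace,
\[
\mathsf q(f)=\alpha\av{(f-\overline f)\zeta(v\cdot\vn)^+},\qquad
\mathsf p(f)=(2-\alpha)\av{f\,((v\cdot\vn)^+)^2}+\tfrac\alpha2\sqrt{\vartheta_B}\,m .
\]
Under \eqref{BC} they equal $\av{f\zeta\,v\cdot\vn}$ and $\av{f(v\cdot\vn)^2}$. Convexity of $h$ and the form of $\log\overline f_k$ give
\begin{equation}\label{flux}
\av{h(f_k)\,v\cdot\vn}\ge\alpha\av{(h(f_k)-h(\overline f_k))(v\cdot\vn)^+}=\alpha J_k+\ep\psi\,\mathsf q(f_k).
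\end{equation}
Also $H_k(0)\le H(0)$ and $\av{f_k(v\cdot\vn)^2}\ge(1-1/k)\mathsf p(f_k)$. Thus $f_k$ satisfies \eqref{Ent}, \eqref{Pre} without defects, with the truncated entropy production and the wall terms $\mathsf q(f_k)$, $(1-1/k)\mathsf p(f_k)$.

By \eqref{Y}, $|\psi\,\mathsf q(f_k)|\le\frac{\alpha}{2\ep}J_k+C\ep m_k$ and $\av{Wf_k}\lesssim1+E_k$. The pressure inequality yields
\[
\int_{\Sigma_\tau}\big(m_k+\mathsf p(f_k)\big)\lesssim1+\ep H(0)+\ep H_k(\tau)+\int_0^\tau H_k .
\]
For small $\ep$, Gr\"onwall's lemma now bounds $H_k$, the entropy production, and the $L^1$ norms of $J_k$, $m_k$, $\mathsf p(f_k)$, uniformly in $k$. Let $f$ be given by (S). The mass of $F_k$ changes by $O(1/k)$, so that of $F$ is constant.

\emph{Boundary condition.} By the biting lemma, after a further extraction, there are increasing sets $A_l$ which exhaust $\Sigma_T$ up to a null set and on each of which $m_k+J_k$ is uniformly integrable. For $L\ge e^2$,
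\[
f_k\le L\overline f_k+\frac{2}{\log L}\,\overline f_k\,h(f_k/\overline f_k).
\]
Hence the outgoing traces, and then the incoming ones, are relatively weakly compact in $L^1(A_l\times\R^3;M|v\cdot\vn|)$. By (S), their limit is the trace of $f$. This gives \eqref{BC}. Lower semicontinuity gives $m,J\in L^1(\Sigma_T)$, and \eqref{Y} gives $\av{fW|v\cdot\vn|}\lesssim J+m$.

\emph{Defects.} Along a subsequence, put
\[
\mathfrak e=\text{weak-(*)}\lim H_k-H,\qquad\mathfrak p(\tau)=\lim\int_{\Sigma_\tau}r\,\mathsf p(f_k)-\int_{\Sigma_\tau}r\,\mathsf p(f),
\]
where the second limit exists by Helly's theorem. Both are non--negative by lower semicontinuity. We have $f_k|v|^2\le4h(f_k)+4e^{|v|^2/4}$, and the entropy restricted to $\{|v|\le L\}$ is lower semicontinuous. Therefore
\[
\lim_{L\to\infty}\limsup_{k\to\infty}\int_{\Omega_\tau}r\av{f_k|v|^2\one_{|v|>L}}\le4\int_0^\tau\mathfrak e,
\]
and \eqref{Pre} follows if $K\ge4\|\Grad\vN\|_\infty$.

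Finally, the expression $\frac\alpha\ep J+\psi\,\mathsf q(f)+K\ep\,\mathsf p(f)$ equals
\[
\alpha\big\langle\big[\ep^{-1}\overline fh(f/\overline f)+\psi\zeta(f-\overline f)+\ep\psi^2\zeta^2e^{\ep|\psi\zeta|}\,\overline f\big](v\cdot\vn)^+\big\rangle+\ep\big(K\mathsf p(f)-c_1m\big),
\]
where $0\le c_1(t,x)\lesssim1$. The square bracket is convex in $(f,m)$ and non--negative by \eqref{Y}. The last term is a non--negative linear functional of $f$ once $K$ is large, independently of $\ep$. The integral of this expression over $A_l\cap\Sigma_\tau$ is thus weakly lower semicontinuous. We add $K\ep\int_{\Sigma_\tau}r\,\mathsf p(f_k)$ to both sides of the entropy inequality for $f_k$ and integrate against a non--negative function of $\tau$. Letting $k\to\infty$ and then $l\to\infty$, we obtain \eqref{Ent}.
\end{proof}

\section{Main result: the hydrodynamic limit}\label{sM}

\begin{mdframed}
\begin{Theorem}[{\bf Hydrodynamic limit}]\label{Main}
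Let $\Omega\subset\R^3$ be a smooth bounded domain, let $T>0$ and $\alpha\in(0,1]$, and assume \eqref{kernel}, \eqref{forcing}. Let $F_\ep$ be weak solutions in the sense of Definition \ref{Def}, with $K$ independent of $\ep$, whose initial data satisfy
\begin{equation}\label{data}
\int_{\Omega\times\R^3}F_\ep(0)=|\Omega|,\qquad H_0:=\limsup_{\ep\to0}\frac{H_\ep(0)}{\ep^2}<\infty,\qquad
\frac{F_\ep(0)-M}{\ep}\to M\mathfrak f_0\ \text{ weakly in }L^1 .
\end{equation}

Then, for all small $\ep$,
\begin{equation}\label{bound}
\sup_{[0,T]}H_\ep+\frac1{\ep^2}\int_{\Omega_T}D_\ep+\frac1\ep\int_{\Sigma_T}J_\ep\lesssim\ep^2 .
\end{equation}
Every sequence $\ep\to0$ has a subsequence along which
\begin{equation}\label{conv}
\frac{F_\ep-M}{\ep}\to\Big(\fR+\vU\cdot v+\fT\,\frac{|v|^2-3}{2}\Big)M\quad\text{weakly in }L^1(\Omega_T\times\R^3;W).
\end{equation}
The limit is a weak solution of \eqref{Theta}--\eqref{OBb} with
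\begin{equation}\label{init}
\vU(0)=\vH[\av{\mathfrak f_0v}],\qquad\Theta(0)=\tfrac25\big(\av{\mathfrak f_0\zeta}+G\big),
\end{equation}
where $\vH$ is the Helmholtz projection. For a.a.\ $\tau\in(0,T)$ it satisfies
\begin{multline}\label{EI}
\int_\Omega\Big(\tfrac12|\vU|^2+\tfrac54\Theta\fT\Big)(\tau)-\tfrac52\Big[\int_\Omega\Theta\fT_B\Big]_0^\tau
+\int_{\Omega_\tau}\Big(\mu|\Grad\vU|^2+\kappa\Grad\Theta\cdot\Grad(\Theta-\fT_B)\Big)\\
\le H_0-\int_{\Omega_\tau}\Big(\tfrac52\Theta\,(\partial_t\fT_B+\vU\cdot\Grad\fT_B)+\fT_B\vU\cdot\Grad G\Big).
\end{multline}
\end{Theorem}
\end{mdframed}

\begin{Remark}
Proposition \ref{Ex} supplies solutions for all data satisfying \eqref{data}. An example is $F_\ep(0)=M(1+\ep\mathfrak f_0)$, with any bounded $\mathfrak f_0(x,v)$ such that $\int_\Omega\av{\mathfrak f_0}=0$. If $H_0$ equals the initial value of $\int_\Omega(\frac12|\vU|^2+\frac54\Theta\fT)$, then \eqref{EI} is Leray's energy inequality for the target problem. For ill--prepared data, $H_0$ also contains the acoustic and non--hydrodynamic parts of the initial fluctuation. The constant in \eqref{bound} depends on $T$.
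\end{Remark}

\begin{Remark}
Only the notation changes if $\Omega$ is the horizontally periodic layer $\mathbb T^2\times(0,1)$. With $G$ affine in $x_3$ and $\fT_B$ constant on each plate, this is the Rayleigh--B\'enard problem at an arbitrary Rayleigh number.
\end{Remark}

The remaining three sections contain the proof. We drop the index $\ep$ from $f$ and related quantities when no confusion can arise.

\section{Uniform bounds}\label{sU}

Fix $\gamma\in C_c^\infty(\frac12,\frac32)$ with $0\le\gamma\le1$ and $\gamma=1$ on $[\frac34,\frac54]$. Set
\[
\Gamma(z)=\int_1^z\gamma,\qquad\Lambda(z)=z-1-\Gamma(z),\qquad g=\Gamma(f),\qquad s=\sqrt f-1 .
\]
Thus $f=1+g+\Lambda(f)$. We have $|\Gamma|\le\frac12$ and $|\Gamma(y)-\Gamma(z)|\lesssim|\sqrt y-\sqrt z|$, so that $\|g\|^2\lesssim\|s\|^2\le E$. The function $\Lambda$ is $1$--Lipschitz and vanishes on $[\frac34,\frac54]$. Let $\chi_L(v)=\chi(v/L)$, where $0\le\chi\le1$ is smooth, equals $1$ for $|v|\le1$, and vanishes for $|v|\ge2$.

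The quantity to be estimated is
\[
X(\tau)=\ep^2+\operatorname*{ess\,sup}_{(0,\tau)}(H+\mathfrak e)+\frac1{\ep^2}\int_{\Omega_\tau}D+\frac1\ep\int_{\Sigma_\tau}J,\qquad0<\tau\le T .
\]
It is finite and non--decreasing. By Fatou's lemma, $H(t)\le X(\tau)$ for every $t\in[0,\tau]$.

\subsection{Essential vs.\ residual points in the interior}

Fix $(t,x)$ with $E<\infty$. By \eqref{Y},
\begin{equation}\label{mom}
\av{Wf}\lesssim1+E,\qquad\|s\|_\nu^2\le\av{\nu(1+f)}\le\eta E+C(\eta)\quad\text{for every }\eta>0 .
\end{equation}
Write $\overline s=\Pi s$ and $s^\perp=s-\overline s$. Expanding $q$, we find
\begin{equation}\label{sq}
\{s\}=s's_*'-ss_*-q .
\end{equation}
So \eqref{gap} and \eqref{bil} give $\|s^\perp\|_\nu\lesssim\sqrt D+\|s\|(\|s\|+\|s^\perp\|_\nu)$. Hence there is $s_0\in(0,1)$, depending only on $b$, such that
\begin{equation}\label{relax}
\|s^\perp\|_\nu\lesssim\sqrt D+\|s\|^2\qquad\text{if }\|s\|\le s_0 .
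\end{equation}
We call $(t,x)$ \emph{essential} if $\|s\|\le s_0$, and \emph{residual} otherwise. Define
\[
\Res=\|s\|^3\ \text{ at essential points},\qquad\Res=\av{\nu(1+f)}\ \text{ at residual points}.
\]
At residual points $E\ge s_0^2$. Therefore $\Res\lesssim E$ everywhere.

\begin{Lemma}\label{Lpt}
Let $Y\perp\mathcal N$ be a polynomial, $\xi\in\mathcal N$ and $R\ge1$. With constants independent of $f$ and $R$,
\begin{gather}
\|s\|_\nu^2\lesssim E+D,\qquad\av{W|\Lambda(f)|}\lesssim E+\sqrt D,\label{pt1}\\
\big|\av{gY}-\tfrac12\av{(\Pi g)^2Y}+2\aav{\widehat Yq}\big|\lesssim D^{3/4}+\Res,\label{pt2}\\
\big|\aav{\xi\chi_R\,\gamma(f)(f'f_*'-ff_*)}\big|\lesssim R^2D+D^{7/8}+\sqrt{D\Res}+e^{-R^2/4}.\label{pt3}
\end{gather}
\end{Lemma}

\begin{proof}
Let $\iota$ be the indicator function of $\{v:|f-1|>\frac14\}$. On this set $|s|\ge\frac1{10}$ and $1+f\lesssim s^2$. Distinguishing the cases $|s^\perp|\ge|s|/2$ and $|\overline s|\ge|s|/2$, we get $(1+f)\iota\lesssim|s^\perp|^2+\overline s^{\,4}$. By \eqref{relax},
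\begin{equation}\label{bad}
\av{\nu(1+f)\iota}\lesssim D+\|s\|^4\qquad\text{at essential points}.
\end{equation}

\emph{Proof of \eqref{pt1}.} At residual points both bounds follow from \eqref{mom}. At essential points the first follows from \eqref{relax}. For the second, \eqref{Y} and \eqref{bad} give
\[
\av{W|\Lambda(f)|}\le\av{W(1+f)\iota}\le8E+\av{(8e^{W/8}+W)\iota}\lesssim E+\av{\iota}^{1/2}\lesssim E+\sqrt D .
\]

\emph{Proof of \eqref{pt2}.} At residual points the left side is $\lesssim1+\sqrt D\lesssim\Res+D^{3/4}$, because $g$ is bounded. Consider an essential point. The function $\varpi(y)=\Gamma((1+y)^2)-2y$ satisfies $|\varpi'(y)|\lesssim\min\{1,|y|\}$ and $|\varpi(y)-y^2|\lesssim|y|^3$ on $\R$. Consequently,
\[
|g-2s-\overline s^{\,2}|\lesssim|s^\perp|\min\{1,|\overline s|+|s^\perp|\}+|\overline s|^3\lesssim|s^\perp|^{3/2}+|\overline s|^3 .
\]
By H\"older's inequality and \eqref{relax}, every polynomial moment of $g-2s-\overline s^{\,2}$ is $O(\delta)$, where $\delta=D^{3/4}+\|s\|^3$. In particular $\|\Pi g-2\overline s\|\lesssim\|s\|^2+\delta$. Since $\|\Pi g\|\lesssim\|s\|\le1$, we obtain
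\[
\av{gY}=2\av{sY}+\av{\overline s^{\,2}Y}+O(\delta),\qquad\av{(\Pi g)^2Y}=4\av{\overline s^{\,2}Y}+O(\delta).
\]
By \eqref{hat} and \eqref{sq}, $\av{sY}=\aav{\widehat Y(s's_*'-ss_*-q)}$. By \eqref{bil}, replacing $s$ by $\overline s$ in the two products costs $O(\|s\|\|s^\perp\|_\nu)=O(\delta)$. Since $\overline s$ is a collision invariant, $\overline s'\,\overline s_*'-\overline s\,\overline s_*=\frac12\{\overline s^{\,2}\}$. Thus
\[
\av{sY}=\tfrac12\av{\overline s^{\,2}Y}-\aav{\widehat Yq}+O(\delta),
\]
and \eqref{pt2} follows.

\emph{Proof of \eqref{pt3}.} Let $P=\gamma(f)\gamma(f_*)\gamma(f')\gamma(f_*')$. The function $P(f'f_*'-ff_*)$ is bounded, and $\aav{\xi P(f'f_*'-ff_*)}=0$ by symmetry. Up to an error $O(e^{-R^2/4})$, we may therefore replace $\gamma(f)$ by $\gamma(f)-P$. By \eqref{qid}, what remains is at most
\[
CR^2D+2\sqrt{DI},\qquad I=\aav{\xi^2(\gamma(f)-P)^2ff_*}.
\]
At residual points, $I\lesssim\av{\nu f}\le\Res$. At essential points we use $(\gamma(f)-P)^2ff_*\lesssim f_*\iota_*+\iota'+\iota_*'$ and $|\xi|\lesssim W\le W'W_*'$. With H\"older's inequality and \eqref{bad}, they give
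\[
I\lesssim\av{\nu f\iota}+\av{W^3\iota}\lesssim\av{\nu f\iota}+\av{\iota}^{3/4}\lesssim D+D^{3/4}+\|s\|^3 .\qedhere
\]
\end{proof}

For $\phi\in C^1([0,T]\times\overline\Omega;\mathcal N)$, define the conservation defect
\[
\mathcal C(\phi;\tau)=\ep\Big[\int_\Omega r\av{g\phi}\Big]_0^\tau+\int_{\Sigma_\tau}r\av{g\phi\,v\cdot\vn}-\int_{\Omega_\tau}r\av{g\,\V\phi}.
\]
Apply \eqref{Green} with $\beta=\Gamma$ and the test function $\phi\chi_R$, where $R=|\log\ep|$. As $g$ is bounded, removing $\chi_R$ from the left side costs $O(e^{-R^2/4})=O(\ep^4)$. Moreover, $R^2D+D^{7/8}\lesssim\ep^{7/2}+\ep^{-1/2}D$. Hence \eqref{pt3} yields
\begin{equation}\label{def}
|\mathcal C(\phi;\tau)|\lesssim\sqrt\ep\,X(\tau)+\Big(X(\tau)\int_{\Omega_\tau}\Res\Big)^{1/2},
\end{equation}
with a constant proportional to the $C^1$ norm of $\phi$. In particular, $|\mathcal C(\phi;\tau)|\lesssim X(\tau)$.

\subsection{Essential vs.\ residual points on the wall}

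A point of $\Sigma_\tau$ is called essential if $|m-1|\le\frac1{16}$. The other points form the set $\Sigma_\tau^{\rm res}$.

\begin{Lemma}\label{Lwall}
Almost everywhere on $\Sigma_T$,
\begin{align}
\av{|g-\Gamma(\overline f)|^2|v\cdot\vn|}&\lesssim J,\label{w1}\\
|\av{\Lambda(f)\zeta\,v\cdot\vn}|&\lesssim\ep^{-1/2}J+\ep^{1/2}m .\label{w2}
\end{align}
At essential points, in addition,
\begin{equation}\label{w3}
\av{W|\Lambda(f)||v\cdot\vn|}\lesssim\ep^{-1/2}J+\ep^3 .
\end{equation}
\end{Lemma}

\begin{proof}
Put $j=\overline f\,h(f/\overline f)$ for all $v$. By \eqref{BC} and convexity, $\av{j|v\cdot\vn|}\le2J$. The first inequality in \eqref{Y} then gives \eqref{w1}.

Since $\overline f$ is radial, $\av{\Lambda(\overline f)\zeta\,v\cdot\vn}=0$. The last inequality in \eqref{Y}, with $y=\sqrt\ep\,W$, gives
\[
W|\Lambda(f)-\Lambda(\overline f)|\le W|f-\overline f|\le\ep^{-1/2}j+\ep^{1/2}mwW^2e^{\sqrt\ep W}.
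\]
As $w\lesssim e^{W/16}$, this proves \eqref{w2}.

Consider an essential point, and let $R=|\log\ep|$. For $|v|\le R$ we have $|\overline f-1|\le\frac18$, so $\Lambda(\overline f)=0$. If $\Lambda(f)\ne0$ at such a velocity, then $|f-\overline f|\ge\frac18$, whence $|\Lambda(f)|\le|f-\overline f|\lesssim j$. These velocities contribute $O(R^2J)$. For $|v|>R$ we use
\[
W|\Lambda(f)|\le W(1+f)\le W+8j+8\overline fe^{W/8},
\]
which contributes $O(J+e^{-R^2/4})$. This proves \eqref{w3}.
\end{proof}

\subsection{Energy estimates}

In this subsection $X$ stands for $X(\tau)$.

\subsubsection{Size of the residual part of the wall}

Take $\beta=\Gamma^2$ and $\phi=(v\cdot\vZ)\chi_L$ in \eqref{Green}, where $\vZ\in C^1(\overline\Omega;\R^3)$ and $L\ge1$. We have $\av{g^2}\av{\nu f}\lesssim\min\{1,E\}(1+E)\lesssim E$. By \eqref{qid}, the integrand on the right side is therefore bounded by
\[
\frac{C(L)}{\ep}\|\vZ\|_\infty\big(D+\sqrt{DE}\big)\le C(L)\|\vZ\|_\infty\Big(\frac{D}{\ep^2}+E\Big).
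\]
The terms at $t=0,\tau$ and the force term are controlled by $\av{g^2}\lesssim E$. Thus
\begin{equation}\label{tr}
\Big|\int_{\Sigma_\tau}r\av{g^2\chi_L(v\cdot\vZ)(v\cdot\vn)}-\int_{\Omega_\tau}r\av{g^2\chi_L\,v\otimes v}:\Grad\vZ\Big|\le C(L)\|\vZ\|_\infty X .
\end{equation}
The choice $\vZ=\vN$ gives
\begin{equation}\label{tr2}
\int_{\Sigma_\tau}\av{g^2\chi_L(v\cdot\vn)^2}\le C(L)X .
\end{equation}
Since $z\gamma(z)$ is bounded,
\begin{equation}\label{Gm}
|\Gamma(\overline f)-\Gamma(m)|\lesssim|\log w|\lesssim\ep W .
\end{equation}
Combining \eqref{tr2} for $L=1$ with \eqref{w1} and \eqref{Gm}, we arrive at
\begin{equation}\label{meas}
|\Sigma_\tau^{\rm res}|\lesssim\int_{\Sigma_\tau}\Gamma(m)^2\lesssim X .
\end{equation}

\subsubsection{Wall pressure term}

We insert $f=1+g+\Lambda(f)$ in \eqref{Pre}. The contributions of the constant $1$ cancel by the divergence theorem. Those of $g$ add up to $\mathcal C(v\cdot\vN;\tau)$. So, for a.a.\ $\tau$,
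\begin{multline*}
\mathfrak p(\tau)+\int_{\Sigma_\tau}r\av{\Lambda(f)(v\cdot\vn)^2}\\
\le-\ep\Big[\int_\Omega r\av{\Lambda(f)\,v\cdot\vN}\Big]_0^\tau+\int_{\Omega_\tau}r\av{\Lambda(f)\V(v\cdot\vN)}+K\int_0^\tau\mathfrak e-\mathcal C(v\cdot\vN;\tau).
\end{multline*}
The right side is $\lesssim X$. Indeed, $\ep\av{|\Lambda(f)||v|}\le\av{|f-1|\,\ep|v|}\lesssim E+\ep^2$ by \eqref{Y}. The second term is handled by \eqref{pt1} and $\sqrt D\le\ep^2+\ep^{-2}D$, and the last by \eqref{def}.

On the left, the essential part of the wall contributes $O(\sqrt\ep X)$ by \eqref{w3}. On the residual part we use $\Lambda(f)\ge f-2$, together with $f\ge\alpha mw$ for incoming velocities. They give $\av{\Lambda(f)(v\cdot\vn)^2}\ge\frac\alpha4m-2$. In view of \eqref{meas}, we conclude that
\begin{equation}\label{quad}
\mathfrak p(\tau)+\int_{\Sigma_\tau^{\rm res}}m\lesssim X .
\end{equation}

\subsubsection{Heat flux dependent term}

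We have $\av{(f-g)\zeta\,v\cdot\vn}=\av{\Lambda(f)\zeta\,v\cdot\vn}$. Using \eqref{w3} at essential points, and \eqref{w2} with \eqref{quad} at residual ones, we obtain
\[
\ep\,\mathfrak p(\tau)+\int_{\Sigma_\tau}|\av{(f-g)\zeta\,v\cdot\vn}|\lesssim\sqrt\ep\,X .
\]
Thus $f$ may be replaced by $g$ in the wall term of \eqref{Ent}. We then express that term through $\mathcal C(\psi\zeta;\tau)$, noting that
\[
\V(\psi\zeta)=\vB\cdot\Grad\psi+\ep\zeta\,\partial_t\psi+\ep\psi\,v\cdot\Grad G .
\]
By \eqref{def}, the result is the \emph{renormalized ballistic energy inequality}: for a.a.\ $\tau$,
\begin{multline}\label{bal}
\Big[H-\ep\int_\Omega r\psi\av{g\zeta}\Big]_0^\tau+\mathfrak e(\tau)+\frac1{\ep^2}\int_{\Omega_\tau}r^2D+\frac\alpha\ep\int_{\Sigma_\tau}rJ\\
+\int_{\Omega_\tau}r\Big(\av{g\vB}\cdot\Grad\psi+\ep\av{g\zeta}\partial_t\psi+\ep\psi\av{gv}\cdot\Grad G\Big)
\lesssim\sqrt\ep\,X+\Big(X\int_{\Omega_\tau}\Res\Big)^{1/2}.
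\end{multline}

By \eqref{pt2}, $|\av{g\vB}|\lesssim E+\sqrt D+D$. Also $\int_{\Omega_\tau}\sqrt D\lesssim\ep\sqrt X$, and the terms containing $\ep\av{g\zeta}$ or $\ep\av{gv}$ are $O(\ep\sqrt X)$. Recall that $\Res\lesssim E$ and $H(0)\lesssim\ep^2$. Taking the essential supremum in time, we find for every $\tau\in(0,T]$ that
\[
X(\tau)\lesssim\ep^2+\ep\sqrt{X(\tau)}+\sqrt\ep\,X(\tau)+\int_0^\tau X+\Big(X(\tau)\int_0^\tau X\Big)^{1/2}.
\]
For small $\ep$, Young's inequality reduces this to $X(\tau)\lesssim\ep^2+\int_0^\tau X$. Gr\"onwall's lemma gives $X(T)\lesssim\ep^2$, which proves \eqref{bound}.

\subsection{Uniform bounds -- summary}

Put $\fg_\ep=g/\ep$ and $\fq_\ep=q/\ep^2$. From \eqref{bound}, \eqref{pt1} and \eqref{meas} we have
\begin{gather}
\sup_{[0,T]}\int_\Omega\av{\fg_\ep^2}+\int_{\Omega_T}\aav{\fq_\ep^2}\lesssim1,\label{u1}\\
\int_{\Omega_T}\Big(\|s\|_\nu^2+\av{W|\Lambda(f)|}+\Res\Big)\lesssim\ep^2,\qquad\int_{\Omega_T}D^{3/4}\lesssim\ep^3,\label{u2}\\
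\int_{\Sigma_T}\Gamma(m)^2\lesssim\ep^2,\qquad\int_{\Sigma_T}J\lesssim\ep^3 .\label{u3}
\end{gather}

\section{Weak convergence towards the target system}\label{sC}

By \eqref{u1}, along a subsequence, $\fg_\ep\to\fg$ weakly-(*) in $L^\infty(0,T;L^2(\Omega\times\R^3;M))$ and $\fq_\ep\to\fq$ weakly in $L^2$ with weight $bMM_*$. Write
\[
\Pi\fg_\ep=\varrho_\ep+\vu_\ep\cdot v+\theta_\ep\frac{|v|^2-3}{2},\qquad p_\ep=\varrho_\ep+\theta_\ep,\qquad\Theta_\ep=\theta_\ep-\tfrac25p_\ep .
\]
Then $p_\ep=\frac13\av{\fg_\ep|v|^2}$ and $\Theta_\ep=\frac25\av{\fg_\ep\zeta}$. We denote the limits of $\varrho_\ep,\vu_\ep,\theta_\ep$ by $\fR-G$, $\vU$, $\fT$.

By \eqref{pt2} and \eqref{u2}, $\av{\fg_\ep Y}=O(\ep)$ in $L^1(\Omega_T)$ for every polynomial $Y\perp\mathcal N$. Hence $\fg=\Pi\fg$. Since
\[
\frac{F_\ep-M}{\ep M}=\frac{r-1}{\ep}+r\fg_\ep+r\frac{\Lambda(f)}{\ep},
\]
the convergence \eqref{conv} follows from \eqref{u2}. Conservation of mass gives $\int_\Omega\fR=0$. At $t=0$, the same identity, the bound $|\Lambda|\lesssim h$ and \eqref{data} show that
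\begin{equation}\label{g0}
\fg_\ep(0)\to\mathfrak f_0-G\quad\text{weakly in }L^2(\Omega\times\R^3;M).
\end{equation}

\subsection{Compactness in space}

We use the averaging lemma of DiPerna and Lions \cite{DL3}. It states that, if $\phi,S,\mathbf S\in L^2(\R^7)$ satisfy $(\partial_t+v\cdot\Grad)\phi=S+{\rm div}_v\mathbf S$, then
\begin{equation}\label{avg}
\Big\|\int\phi\,\chi_L\dd v\Big\|_{L^2(\R;H^{1/4}(\R^3))}\le C(L)\big(\|\phi\|_{L^2}+\|S\|_{L^2}+\|\mathbf S\|_{L^2}\big).
\end{equation}
By rescaling time, the same constant works for $\ep\partial_t+v\cdot\Grad$.

\begin{Lemma}\label{Lcomp}
Let $\beta\in\{\Gamma,\Gamma^2\}$, let $Y$ be a polynomial, and extend $a_\ep=\ep^{-1}\av{\beta(f)Y}$ by zero outside $\Omega_T$. Then
\[
\lim_{y\to0}\ \sup_\ep\ \|a_\ep(\cdot,\cdot+y)-a_\ep\|_{L^2(\R\times\R^3)}=0 .
\]
\end{Lemma}

\begin{proof}
\emph{Cut--off near the wall.} Let $\eta$ be smooth and non--increasing, with $\eta'=-1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. For small $\delta$ and $\vZ=\eta({\rm dist}(x,\partial\Omega)/\delta)\vN$, we have
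\[
v\otimes v:\Grad\vZ=\delta^{-1}|\eta'|(v\cdot\vN)^2+O(|v|^2).
\]
Let $\Omega^\delta_T$ be the part of $\Omega_T$ within distance $\delta$ of the wall. Then \eqref{tr} and \eqref{tr2} give
\[
\int_{\Omega_T^\delta}\av{\fg_\ep^2\chi_L(v\cdot\vN)^2}\le C(L)\delta .
\]
The complement of $\{|v|\le L,\ |v\cdot\vN|\ge1/L\}$ has Gaussian measure tending to $0$ as $L\to\infty$. Since $|\beta(f)|\le|g|$, the Cauchy--Schwarz inequality and \eqref{u1} give $\|a_\ep\|_{L^2(\Omega_T^\delta)}\le C(L)\sqrt\delta+c_L$, where $c_L\to0$. This norm is thus small with $\delta$, uniformly in $\ep$.

By \eqref{u1}, large velocities and times near $0$ or $T$ also make uniformly small contributions. It is therefore enough to treat $a=\int\phi\dd v$, where $\phi=\ep^{-1}\beta(f)\Psi$ and $\Psi\in C_c^\infty(\Omega_T\times\R^3)$ is fixed.

\emph{Interior estimate.} By \eqref{Green} and \eqref{qid}, $\V\phi=S_1+S_2$, with
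\begin{align*}
S_1&=\ep^{-1}\beta(f)\V\Psi+2r\Psi\beta'(f)\sqrt f\iint\fq_\ep\,bM_*\dd\omega\dd v_*,\\
S_2&=r\Psi\beta'(f)\iint\big(\ep^2\fq_\ep^2+2\fq_\ep\sqrt f\,s_*\big)bM_*\dd\omega\dd v_* .
\end{align*}
By \eqref{u1} and \eqref{u2},
\[
\|\phi\|_{L^2}+\|S_1\|_{L^2}\lesssim1,\qquad\|S_2\|_{L^1}\lesssim\ep,\qquad\|a\|_{L^\infty}\lesssim1/\ep .
\]

We split $\phi$ by means of the resolvent, as in \cite{GLPS}. Extend $G$ to a function in $C_c^\infty(\R^3)$. The flow of $\V$ on $\R^7$ preserves volume, so $(\lambda+\V)^{-1}$ has norm at most $1/\lambda$ on $L^1$ and on $L^2$. Hence
\[
\phi=\phi_1+\phi_2,\qquad\phi_1=(\lambda+\V)^{-1}(\lambda\phi+S_1),\qquad\phi_2=(\lambda+\V)^{-1}S_2 .
\]
Choose $L$ with $\chi_L=1$ on the support of $\Psi$, and put $a_i=\int\phi_i\chi_L\dd v$. Both $\phi_1$ and $\V\phi_1$ are bounded in $L^2$ by $C(\lambda)$. By \eqref{avg} with $\mathbf S=-\ep\phi_1\Grad G$, the function $a_1$ is bounded by $C(\lambda)$ in $L^2(\R;H^{1/4})$. Moreover, $\|a_2\|_{L^1}\lesssim\ep/\lambda$. Writing $\delta_ya=a(\cdot,\cdot+y)-a$, we get
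\[
\|\delta_ya\|_{L^2}^2\le\|\delta_ya\|_{L^2}\|\delta_ya_1\|_{L^2}+\|\delta_ya\|_{L^\infty}\|\delta_ya_2\|_{L^1}\le C(\lambda)|y|^{1/4}+C/\lambda .
\]
Let $y\to0$ and then $\lambda\to\infty$.
\end{proof}

The lemma says that spatial mollifications approximate $a_\ep$ in $L^2(\Omega_T)$ uniformly in $\ep$. Mollification is a compact operator on $L^2(\Omega)$. So, for any bounded operators $P_n$ on $L^2(\Omega)$ that tend strongly to zero,
\begin{equation}\label{tail}
\lim_{n\to\infty}\sup_\ep\|P_na_\ep\|_{L^2(\Omega_T)}=0 .
\end{equation}
The same holds for vector valued moments.

\begin{Lemma}\label{LR}
We have $\int_{\Omega_T}\Res=o(\ep^2)$.
\end{Lemma}

\begin{proof}
The function $a_\ep=\av{g^2}/\ep$ is $O(\ep)$ in $L^\infty(0,T;L^1(\Omega))$, so each of its mollifications tends to zero in $L^2$. By Lemma \ref{Lcomp}, $a_\ep\to0$ in $L^2(\Omega_T)$. Hence $|\{\av{g^2}>c\}|=o(\ep^2)$ for every $c>0$.

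Fix $\sigma\in(0,s_0)$ and let $A=\{(t,x):\|s\|>\sigma\}$. Since $h$ is superlinear, $\|s\|^2\le C(\eta)\av{g^2}+\eta E$ for every $\eta>0$. Chebyshev's inequality gives $|A|\le o(\ep^2)+C\eta\sigma^{-2}\ep^2$, and therefore $|A|=o(\ep^2)$.

Outside $A$ we have $\Res\le\sigma E$. On $A$ we have $\Res\le\av{\nu(1+f)}\le\sigma E+C(\sigma)$, by \eqref{mom}. Thus $\limsup\ep^{-2}\int_{\Omega_T}\Res\lesssim\sigma$, and $\sigma$ is arbitrary.
\end{proof}

Estimate \eqref{def} now improves to
\begin{equation}\label{def2}
\sup_{\tau\in[0,T]}|\mathcal C(\phi;\tau)|=o(\ep^2).
\end{equation}
Evaluating the Gaussian moments in \eqref{pt2}, we also get, with errors tending to zero in $L^1(\Omega_T)$,
\begin{equation}\label{fluxes}
\begin{aligned}
\ep^{-2}\av{g\tA}&=\vu_\ep\otimes\vu_\ep-\tfrac13|\vu_\ep|^2\mathbb I-2\aav{\widehat\tA\fq_\ep}+o(1),\\
\ep^{-2}\av{g\vB}&=\tfrac52\theta_\ep\vu_\ep-2\aav{\widehat\vB\fq_\ep}+o(1).
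\end{aligned}
\end{equation}

\subsection{Constraints and boundary conditions}

By \eqref{u3}, $m\to1$ in measure, and we may assume that $\Gamma(m)/\ep\to\mathfrak m$ weakly in $L^2(\Sigma_T)$. For $v$ in a bounded set, $(\Gamma(\overline f)-\Gamma(m))/\ep$ is bounded by \eqref{Gm}, and it equals $m(w-1)/\ep$ at essential points. It therefore tends to $\frac12\fT_B(|v|^2-4)$ in $L^2$. By \eqref{w1} and \eqref{u3}, $(g-\Gamma(\overline f))/\ep\to0$ in $L^2(\Sigma_T\times\R^3;M|v\cdot\vn|)$.

In the interior, $|\gamma(f)\sqrt{ff_*}-1|\lesssim|s|+|s_*|$, which tends to zero in $L^2$ with weight $bMM_*$ by \eqref{u2}. We divide \eqref{Green}, with $\beta=\Gamma$, by $\ep$ and pass to the limit using \eqref{qid}. For $\phi\in C_c^1((0,T)\times\overline\Omega\times\R^3)$ this gives
\begin{equation}\label{lim}
\int_{\Sigma_T}\big\langle\big(\mathfrak m+\tfrac12\fT_B(|v|^2-4)\big)\phi\,v\cdot\vn\big\rangle-\int_{\Omega_T}\av{\fg\,v\cdot\Grad\phi}=2\int_{\Omega_T}\aav{\phi\,\fq}.
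\end{equation}
In particular, in the sense of distributions,
\begin{equation}\label{lim2}
v\cdot\Grad\fg=v\cdot\Grad(\fR-G+\fT)+v\otimes v:\Grad\vU+\vB\cdot\Grad\fT=2\iint\fq\,bM_*\dd\omega\dd v_* .
\end{equation}
The right side belongs to $L^2(\Omega_T\times\R^3;\nu^{-1}M)$. So the coefficients of the polynomial in the middle lie in $L^2(\Omega_T)$. By Korn's inequality, $\fR,\vU,\fT\in L^2(0,T;W^{1,2}(\Omega))$.

Integrating by parts in \eqref{lim}, we see that the trace of $\fg$ is $\mathfrak m+\frac12\fT_B(|v|^2-4)$. Comparing coefficients,
\[
\vU|_{\partial\Omega}=0,\qquad\fT|_{\partial\Omega}=\fT_B .
\]

The function $\fq$ inherits the symmetries of $q$, so $\aav{\phi\,\fq}=\frac14\aav{\{\phi\}\fq}$. Testing \eqref{lim2} with $1$ and $v$ gives $\Div\vU=0$ and $\Grad(\fR-G+\fT)=0$. As $\fR$ and $G$ have zero mean, the first line of \eqref{OB} holds. It follows that $\Theta_\ep\to\Theta$ weakly, with $\Theta$ given by \eqref{Theta}, and that \eqref{OBb} holds.

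Testing \eqref{lim2} with $\widehat\tA$ and $\widehat\vB$, and using \eqref{coef}, we get
\begin{equation}\label{NF}
2\aav{\widehat\tA\fq}=\mu(\Grad\vU+\Grad^t\vU),\qquad2\aav{\widehat\vB\fq}=\kappa\Grad\Theta .
\end{equation}

\subsection{Momentum and heat equations}

Let $\varphi$ and $\bfphi$ be smooth and compactly supported in $[0,T]\times\Omega$, with $\Div\bfphi=0$. We apply \eqref{def2} to $\phi=v\cdot\bfphi$ and $\phi=\zeta\varphi$, and use \eqref{fluxes} and $r=1+O(\ep)$. Uniformly in $\tau$,
\begin{align}
\Big[\int_\Omega\vu_\ep\cdot\bfphi\Big]_0^\tau
&=\int_{\Omega_\tau}\Big(\vu_\ep\cdot\partial_t\bfphi+\big(\vu_\ep\otimes\vu_\ep-2\aav{\widehat\tA\fq_\ep}\big):\Grad\bfphi+\varrho_\ep\Grad G\cdot\bfphi\Big)+o(1),\label{M1}\\
\tfrac52\Big[\int_\Omega\Theta_\ep\varphi\Big]_0^\tau
&=\int_{\Omega_\tau}\Big(\tfrac52\Theta_\ep\partial_t\varphi+\big(\tfrac52\theta_\ep\vu_\ep-2\aav{\widehat\vB\fq_\ep}\big)\cdot\Grad\varphi+\varphi\,\vu_\ep\cdot\Grad G\Big)+o(1).\label{M2}
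\end{align}

For test functions independent of time, $\int_\Omega\vu_\ep\cdot\bfphi$ and $\int_\Omega\Theta_\ep\varphi$ thus differ by $o(1)$ from functions bounded in $W^{1,1}(0,T)$. They are relatively compact in $L^2(0,T)$. The functions $\varphi$ are dense in $L^2(\Omega)$, and the fields $\bfphi$ are dense in the range of $\vH$. Approximating the identity and $\vH$ by projections onto finitely many such functions, and using \eqref{tail}, we conclude that
\begin{equation}\label{strong}
\vH[\vu_\ep]\to\vU,\qquad\Theta_\ep\to\Theta\qquad\text{in }L^2(\Omega_T).
\end{equation}

All linear terms in \eqref{M1}, \eqref{M2} converge, by \eqref{g0} and \eqref{NF}. The force $(\fR-G)\Grad G$ differs from $\fR\Grad G$ by a gradient. Only the two convective terms remain.

\section{Propagation of acoustic waves}\label{sA}

We claim that, for every $\tau\in(0,T]$,
\begin{equation}\label{goal}
\int_{\Omega_\tau}\vu_\ep\otimes\vu_\ep:\Grad\bfphi\to\int_{\Omega_\tau}\vU\otimes\vU:\Grad\bfphi,\qquad
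\int_{\Omega_\tau}\theta_\ep\vu_\ep\cdot\Grad\varphi\to\int_{\Omega_\tau}\Theta\vU\cdot\Grad\varphi .
\end{equation}
Here $\bfphi$ is as in \eqref{M1}, while $\varphi\in C^1([0,T]\times\overline\Omega)$ need not vanish on the wall. This generality is required for the energy inequality.

Write $\vu_\ep=\vH[\vu_\ep]+\vH^\perp[\vu_\ep]$ and $\theta_\ep=\Theta_\ep+\frac25p_\ep$. The field $\vH^\perp[\vu_\ep]$ tends weakly to zero. The weak limit of $p_\ep$ depends only on $t$, and $\int_\Omega\vU\cdot\Grad\varphi=0$. By \eqref{strong}, the claim reduces to
\begin{equation}\label{goal2}
\int_{\Omega_\tau}\vH^\perp[\vu_\ep]\otimes\vH^\perp[\vu_\ep]:\Grad\bfphi\to0,\qquad\int_{\Omega_\tau}p_\ep\vH^\perp[\vu_\ep]\cdot\Grad\varphi\to0 .
\end{equation}

\subsection{Acoustic equation}

Let $(e_k)_{k\ge0}$ be an orthonormal basis of Neumann eigenfunctions, $-\Delta_xe_k=\lambda_ke_k$, with $0=\lambda_0<\lambda_1\le\dots$. The fields $\lambda_k^{-1/2}\Grad e_k$, $k\ge1$, form an orthonormal basis of the range of $\vH^\perp$. Consider
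\[
\phi_k^1=\tfrac13|v|^2e_k,\qquad\phi_k^2=v\cdot\Grad e_k .
\]
They satisfy
\[
\V\phi_k^1=\big(\tfrac53v+\tfrac23\vB\big)\cdot\Grad e_k+O(\ep|v|),\qquad
\V\phi_k^2=-\lambda_k\phi_k^1+\tA:\Grad^2e_k+O(\ep).
\]
On the wall, both functions are invariant under $v\mapsto R_xv$, and so is $\Gamma(\overline f)$. Hence $\av{\Gamma(\overline f)\phi_k^i\,v\cdot\vn}=0$. By \eqref{w1} and \eqref{u3},
\begin{equation}\label{werr}
\ep^{-1}\av{g\phi_k^i\,v\cdot\vn}=O(\sqrt\ep)\quad\text{in }L^2(\Sigma_T).
\end{equation}

Define
\[
a_k(\tau)=\int_\Omega rp_\ep(\tau)e_k-\frac{\mathcal C(\phi_k^1;\tau)}{\ep^2},\qquad
c_k(\tau)=\int_\Omega r\vu_\ep(\tau)\cdot\Grad e_k-\frac{\mathcal C(\phi_k^2;\tau)}{\ep^2}.
\]
The corrections tend uniformly to zero by \eqref{def2}, so $a_k$ and $c_k$ are bounded. By the definition of $\mathcal C$, they are absolutely continuous. Using \eqref{fluxes} and \eqref{werr}, we find
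\[
\ep\frac{{\rm d}a_k}{{\rm d}t}=\tfrac53c_k+o(1),\qquad\ep\frac{{\rm d}c_k}{{\rm d}t}=-\lambda_ka_k+o(1)\qquad\text{in }L^1(0,T).
\]

For fixed $n$, set
\[
p=\sum_{k=0}^na_ke_k,\qquad\vz=\sum_{k=1}^n\lambda_k^{-1}c_k\Grad e_k .
\]
These functions are smooth in $x$ and bounded uniformly in $\ep$. The field $\vz$ is a gradient and satisfies $\vz\cdot\vn=0$. They solve
\begin{equation}\label{wave}
\ep\partial_tp+\tfrac53\Div\vz=o(1),\qquad\ep\partial_t\vz+\Grad p=o(1)\qquad\text{in }L^1(0,T;C(\overline\Omega)).
\end{equation}
Moreover, \eqref{tail} gives
\begin{equation}\label{trunc}
\lim_{n\to\infty}\limsup_{\ep\to0}\Big(\|p_\ep-p\|_{L^2(\Omega_T)}+\|\vH^\perp[\vu_\ep]-\vz\|_{L^2(\Omega_T)}\Big)=0 .
\end{equation}

\subsection{Convergence of the convective terms}

Since $\vz$ is a gradient, $\Div(\vz\otimes\vz)=\vz\,\Div\vz+\frac12\Grad|\vz|^2$. With \eqref{wave} we obtain, up to errors that vanish in $L^1(\Omega_T)$,
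\begin{align*}
\Div(\vz\otimes\vz)&=-\tfrac35\ep\,\partial_t(p\,\vz)+\Grad\big(\tfrac12|\vz|^2-\tfrac3{10}p^2\big)+o(1),\\
\Div(p\,\vz)&=-\ep\,\partial_t\big(\tfrac12|\vz|^2+\tfrac3{10}p^2\big)+o(1).
\end{align*}
Multiply the first identity by $\bfphi$ and the second by $\varphi$, and integrate over $\Omega_\tau$. The gradient term drops out because $\bfphi$ is solenoidal. The time derivatives contribute $O(\ep)$. No wall term appears, since $\vz\cdot\vn=0$. Therefore
\[
\int_{\Omega_\tau}\vz\otimes\vz:\Grad\bfphi\to0,\qquad\int_{\Omega_\tau}p\,\vz\cdot\Grad\varphi\to0
\]
for each $n$. By \eqref{trunc}, this proves \eqref{goal2}, and hence \eqref{goal}.

We can now let $\ep\to0$ in \eqref{M1} and \eqref{M2}. This gives the evolution equations in \eqref{OB}, with the initial data \eqref{init} supplied by \eqref{g0}. Weak continuity in time follows from these equations and the bound in $L^\infty(0,T;L^2(\Omega))$.

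\subsection{Energy inequality}

It remains to pass to the limit in \eqref{bal}, divided by $\ep^2$. The right side tends to zero by Lemma \ref{LR}. We discard $\mathfrak e$ and $J$, multiply by a bounded function $\eta(\tau)\ge0$, and integrate in $\tau$.

For the entropy, take a bounded function $\phi(t,x,v)$. The inequality stated after \eqref{Y} gives
\[
\frac{h(f)}{\ep^2}\ge\phi\,\frac{f-1}{\ep}-\frac12\phi^2-O(\ep).
\]
Let $\ep\to0$, and then let $\phi$ approach $\fg$ in $L^2$. Using the first line of \eqref{OB}, we get
\[
\liminf_{\ep\to0}\int_0^T\eta\,\frac{H}{\ep^2}\ge\frac12\int_{\Omega_T}\eta\av{\fg^2}
=\int_{\Omega_T}\eta\Big(\tfrac12|\vU|^2+\tfrac54\Theta\fT\Big).
\]

For the dissipation, put $\phi=\widehat\tA:\Grad\vU+\widehat\vB\cdot\Grad\Theta$. By \eqref{hat}, \eqref{coef} and \eqref{NF},
\[
\tfrac\mu2|\Grad\vU+\Grad^t\vU|^2+\kappa|\Grad\Theta|^2=\tfrac14\aav{\{\phi\}^2}=\tfrac12\aav{\{\phi\}\fq}.
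\]
By the Cauchy--Schwarz inequality, this quantity is at most $\aav{\fq^2}$. Since $\vU$ is solenoidal and vanishes on the wall, weak lower semicontinuity gives
\[
\liminf_{\ep\to0}\frac1{\ep^4}\int_{\Omega_\tau}r^2D\ge\int_{\Omega_\tau}\Big(\mu|\Grad\vU|^2+\kappa|\Grad\Theta|^2\Big).
\]

Finally, $\psi\to\fT_B$ in $C^1([0,T]\times\overline\Omega)$. So \eqref{fluxes}, \eqref{NF} and \eqref{goal} with $\varphi=\fT_B$ yield, boundedly in $\tau$,
\[
\frac1{\ep^2}\int_{\Omega_\tau}r\av{g\vB}\cdot\Grad\psi\to\int_{\Omega_\tau}\big(\tfrac52\Theta\vU-\kappa\Grad\Theta\big)\cdot\Grad\fT_B .
\]
The other terms of \eqref{bal} are linear in $\av{g\zeta}=\frac52\ep\Theta_\ep$ and $\av{gv}=\ep\vu_\ep$, and pass to the limit by weak convergence and \eqref{g0}. As $\eta$ is arbitrary, we obtain \eqref{EI}. This proves Theorem \ref{Main}. \qed

\begin{thebibliography}{99}
\small

\bibitem{AEMN} L.~Arkeryd, R.~Esposito, R.~Marra, A.~Nouri. Stability for Rayleigh--B\'enard convective solutions of the Boltzmann equation. \emph{Arch. Ration. Mech. Anal.} 198 (2010), 125--187.

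\bibitem{AM} L.~Arkeryd, N.~Maslova. On diffuse reflection at the boundary for the Boltzmann equation and related equations. \emph{J. Stat. Phys.} 77 (1994), 1051--1077.

\bibitem{BGL} C.~Bardos, F.~Golse, C.~D.~Levermore. Fluid dynamic limits of kinetic equations II. Convergence proofs for the Boltzmann equation. \emph{Comm. Pure Appl. Math.} 46 (1993), 667--753.

\bibitem{BP} R.~Beals, V.~Protopopescu. Abstract time-dependent transport equations. \emph{J. Math. Anal. Appl.} 121 (1987), 370--405.

\bibitem{BFO} P.~Bella, E.~Feireisl, F.~Oschmann. Rigorous derivation of the Oberbeck--Boussinesq approximation revealing unexpected term. \emph{Comm. Math. Phys.} 403 (2023), 1245--1273.

\bibitem{CF} N.~Chaudhuri, E.~Feireisl. Navier--Stokes--Fourier system with Dirichlet boundary conditions. \emph{Appl. Anal.} 101 (2022), 4076--4094.

\bibitem{DL} R.~J.~DiPerna, P.-L.~Lions. On the Cauchy problem for Boltzmann equations: global existence and weak stability. \emph{Ann. of Math.} 130 (1989), 321--366.

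\bibitem{DL3} R.~J.~DiPerna, P.-L.~Lions. Global weak solutions of Vlasov--Maxwell systems. \emph{Comm. Pure Appl. Math.} 42 (1989), 729--757.

\bibitem{DL2} R.~J.~DiPerna, P.-L.~Lions. Global solutions of Boltzmann's equation and the entropy inequality. \emph{Arch. Ration. Mech. Anal.} 114 (1991), 47--55.

\bibitem{EGKM} R.~Esposito, Y.~Guo, C.~Kim, R.~Marra. Stationary solutions to the Boltzmann equation in the hydrodynamic limit. \emph{Ann. PDE} 4 (2018); arXiv:1502.05324.

\bibitem{EML} R.~Esposito, R.~Marra, J.~L.~Lebowitz. Solutions to the Boltzmann equation in the Boussinesq regime. \emph{J. Stat. Phys.} 90 (1998), 1129--1178.

\bibitem{FF} F.~Fanelli, E.~Feireisl. Thermally driven fluid convection in the incompressible limit regime. arXiv preprint, 2023.

\bibitem{FN} E.~Feireisl, A.~Novotn\'y. \emph{Singular Limits in Thermodynamics of Viscous Fluids}. Second edition, Birkh\"auser, 2017.

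\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame, R.~Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.} 76 (1988), 110--125.

\bibitem{GSR1} F.~Golse, L.~Saint-Raymond. The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels. \emph{Invent. Math.} 155 (2004), 81--161.

\bibitem{GSR2} F.~Golse, L.~Saint-Raymond. The incompressible Navier--Stokes limit of the Boltzmann equation for hard cutoff potentials. \emph{J. Math. Pures Appl.} 91 (2009), 508--552.

\bibitem{Gr} H.~Grad. Asymptotic theory of the Boltzmann equation II. In \emph{Rarefied Gas Dynamics}, Vol.~I, Academic Press, 1963, 26--59.

\bibitem{JM} N.~Jiang, N.~Masmoudi. Boundary layers and incompressible Navier--Stokes--Fourier limit of the Boltzmann equation in bounded domain I. \emph{Comm. Pure Appl. Math.} 70 (2017), 90--171.

\bibitem{JZ} N.~Jiang, X.~Zhang. The Boltzmann equation with incoming boundary condition: global solutions and Navier--Stokes limit. arXiv:1701.04144.

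\bibitem{LevM} C.~D.~Levermore, N.~Masmoudi. From the Boltzmann equation to an incompressible Navier--Stokes--Fourier system. \emph{Arch. Ration. Mech. Anal.} 196 (2010), 753--809.

\bibitem{Li} P.-L.~Lions. Compactness in Boltzmann's equation via Fourier integral operators and applications III. \emph{J. Math. Kyoto Univ.} 34 (1994), 539--584.

\bibitem{LM1} P.-L.~Lions, N.~Masmoudi. Une approche locale de la limite incompressible. \emph{C. R. Acad. Sci. Paris S\'er. I} 329 (1999), 387--392.

\bibitem{LM2} P.-L.~Lions, N.~Masmoudi. From the Boltzmann equations to the equations of incompressible fluid mechanics I, II. \emph{Arch. Ration. Mech. Anal.} 158 (2001), 173--193, 195--211.

\bibitem{MSR} N.~Masmoudi, L.~Saint-Raymond. From the Boltzmann equation to the Stokes--Fourier system in a bounded domain. \emph{Comm. Pure Appl. Math.} 56 (2003), 1263--1293.

\bibitem{Mi1} S.~Mischler. On the initial boundary value problem for the Vlasov--Poisson--Boltzmann system. \emph{Comm. Math. Phys.} 210 (2000), 447--466.

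\bibitem{Mi2} S.~Mischler. Kinetic equations with Maxwell boundary conditions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010), 719--760.

\bibitem{SR} L.~Saint-Raymond. \emph{Hydrodynamic Limits of the Boltzmann Equation}. Lecture Notes in Mathematics 1971, Springer, 2009.

\end{thebibliography}

\end{document}
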